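\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\by}{\mathbf y}
\newcommand{\bY}{\mathbf Y}
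\newcommand{\TV}{d_{\rm TV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Comparison of high-dimensional statistical models:\\ Fisher information and Gaussian approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\{P_\theta\}$ and $\{Q_\theta\}$ be two statistical models with a common parameter $\theta\in\Theta\subset\R^d$, both differentiable in quadratic mean to order $s>1$. Suppose that the Fisher information of the second model does not exceed that of the first. Under dimension-free moment and identifiability conditions, we show that $(1+\eps)n$ observations from $P_\theta$ can be transformed, without knowledge of $\theta$, into $n$ observations from $Q_\theta$ with total variation error $O(\sqrt n\,(d/n)^{s/2})$. This rate is sharp, and the factor $1+\eps$ cannot be dropped. It follows that, for $d\le n^\alpha$ and $s>\frac1{1-\alpha}$, every such model is equivalent to a Gaussian one for all decision problems with bounded loss, up to a factor $1+o(1)$ in the sample size. In the same range, we construct estimators $\hat\theta$ for which the whole vector $\sqrt n(\hat\theta-\theta)$ is close in total variation to a Gaussian vector with nearly efficient covariance. No product structure, log-concavity or Poincar\'e inequality is needed.
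\end{abstract}

\section{Introduction}

In classical asymptotic statistics, a regular model is locally a Gaussian shift model. Its Fisher information therefore determines what can be achieved in any problem of estimation or testing. This paper studies what remains of that principle when the dimension $d$ of the parameter is as large as $n^\alpha$, where $n$ is the sample size and $\alpha<1$ is arbitrary.

For one decision problem, estimation of a functional $f(\theta)$ of H\"older smoothness $s$, much is known. In the Gaussian shift model the optimal rate is $n^{-1/2}+(d/n)^{s/2}$, and efficient estimation is possible for $s>\frac1{1-\alpha}$; see \cite{KZ} and the earlier theory in \cite{Nem}. Koltchinskii \cite{K22} proved reduction theorems that carry these facts over to any model in which some estimator $\hat\theta$ of the whole parameter is approximately normal. He identified this hypothesis as the main obstacle. The maximum likelihood estimator can violate it once $d$ exceeds $\sqrt n$ \cite{Portnoy}, and in \cite{K22} it is verified for all $\alpha<1$ only for models with independent components and for models satisfying a Poincar\'e inequality, by means of \cite{CFP}. Later work \cite{ZLZ,KL,Lin,CK} avoids the hypothesis by correcting the bias of one smooth functional at a time. It does not say whether the model itself can be reduced to a Gaussian one.

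We prove that it can, under the same condition $s>\frac1{1-\alpha}$, where $s$ is now the smoothness of the model. The reduction works in both directions and does not depend on the decision problem. We also prove that approximately normal estimators of the whole parameter exist throughout this range.

\subsection{Comparison of experiments}

All sample spaces are standard Borel and all models are dominated. For models $\cP=\{P_\theta:\theta\in\Theta\}$ and $\cQ=\{Q_\theta:\theta\in\Theta\}$, Le Cam's \emph{deficiency} is
\[
\delta(\cP,\cQ):=\inf_{\cK}\sup_{\theta\in\Theta}\TV(\cK P_\theta,Q_\theta),
\]
where $\cK$ ranges over Markov kernels and $\TV(P,Q):=\sup_C|P(C)-Q(C)|$. For a loss with values in $[0,1]$, any risk function attainable in $\cQ$ can be reproduced in $\cP$ with a uniform error arbitrarily close to $\delta(\cP,\cQ)$. We write $\cP^t$ for the model of $\lceil t\rceil$ i.i.d.\ observations from $P_\theta$.

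One linear Gaussian model can be transformed exactly into another if and only if their Fisher informations are ordered \cite{HT}. In fixed dimension, local asymptotic normality extends this to regular models \cite{LC86,Mammen}. Gaussian approximation in growing or infinite dimension was studied in \cite{LC85,Nussbaum,Carter,RS}, among other papers. These works compare samples of equal size. For instance, the bound of \cite{Carter} for a multinomial model with $d$ cells is of order $d\log d/\sqrt n$. Comparisons of free energies and posteriors with those of Gaussian models were recently obtained in \cite{ZR}.

With equal sample sizes, no general result can hold for all $\alpha<1$: it already fails for linear regression (Theorem \ref{th:lower} below). We show that an arbitrarily small fraction of additional observations removes the obstruction.

\subsection{Regularity classes and notation}

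The space $\R^d$ carries the Euclidean norm. A tensor is a multilinear form on $\R^d$, with the operator norm $\|T\|:=\sup_{\|u_j\|\le1}|T[u_1,\dots,u_k]|$. H\"older norms $\|\cdot\|_{C^s}$ are defined through the operator norms of derivatives, as in \cite{K22}. The Hellinger distance is $H(P,Q):=\|\sqrt p-\sqrt q\|_{L_2}$, so that $\TV(P^n,Q^n)\le\sqrt n\,H(P,Q)$.

The word ``bounded'' and the symbols $\lesssim$ and $O(\cdot)$ refer to constants that do not depend on $n$, $d$, $\theta$ or the particular model. They may depend on fixed numbers such as $s,\kappa,\eps,\alpha,\gamma,A$, on the degrees of polynomials, and on the constants $K,K_p$ below.

A random tensor $T$ is called \emph{tame} if
\[
\sup_{\|u_j\|\le1}\bigl\|T[u_1,\dots,u_k]\bigr\|_{L_p}\le K_p\quad\text{for all }p\ge1 .
\]
The supremum is outside the expectation, so this restricts one-dimensional projections only. By H\"older's inequality, tensor products of tame tensors are tame, and their expectations have bounded operator norms. A \emph{tame polynomial} is a sum $\sum_{k\ge1}S_k(y)[h,\dots,h]$ of bounded degree with symmetric tame coefficients $S_k$.

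\begin{definition}
Let $s>1$ and $\Theta\subset\R^d$. A model $\cP$ with densities $p_\theta$ is \emph{$s$-regular at $\theta$} if there is a polynomial $S_\theta(h,y)$, tame under $P_\theta$, whose linear coefficient $S_{\theta,1}$ has mean zero and which satisfies
\[
\bigl\|\sqrt{p_{\theta+h}}-(1+S_\theta(h,\cdot))\sqrt{p_\theta}\bigr\|_{L_2}\le K\|h\|^s
\quad\text{whenever }\theta+h\in\Theta,\ \|h\|\le K^{-1}.
\]
The Fisher information is $I_\cP(\theta):=4\,\E_\theta\, S_{\theta,1}\otimes S_{\theta,1}$. The model is \emph{$s$-regular} if this holds at every $\theta\in\Theta$ with the same constants.
\end{definition}

This is differentiability in quadratic mean of order $s$. The set $\Theta$ is arbitrary, and the mean zero condition is automatic at its interior points.

\section{Main results}

The model that supplies the data has to identify the parameter at the usual rate.

\begin{assumption}\label{as}
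For all $\theta\in\Theta$, $I_\cP(\theta)\succeq K^{-1}I_d$. For every $n$, there is an estimator $\tilde\theta_n\in\Theta$ in the model $\cP^n$ such that
\[
\sup_{\theta\in\Theta}\E_\theta\bigl(\|\tilde\theta_n-\theta\|\wedge1\bigr)^s\le K(d/n)^{s/2}.
\]
\end{assumption}

\begin{remark}\label{rem:pilot}
In an $s$-regular model, such an estimator exists if
\begin{equation}\label{ident}
H(P_\theta,P_{\theta'})\gtrsim\|\theta-\theta'\|,\qquad\theta,\theta'\in\Theta .
\end{equation}
Indeed, the Hellinger and Euclidean distances are then equivalent, so the model has metric dimension $O(d)$. The estimators of Le Cam and Birg\'e \cite{Birge} then satisfy $\Prob_\theta\{\|\tilde\theta_n-\theta\|\ge t\}\lesssim e^{-cnt^2}$ for $t\ge C\sqrt{d/n}$.
\end{remark}

\subsection{Bounds on deficiency and normal approximation}

The following comparison theorem is the main result of the paper.

\begin{theorem}\label{th:main}
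Let $s>1$ and $\kappa,\eps>0$. Let $\cP$ and $\cQ$ be $s$-regular models on $\Theta\subset\R^d$, and let $\cP$ satisfy Assumption \ref{as}. If
\[
I_\cQ(\theta)\preceq\kappa\, I_\cP(\theta),\qquad\theta\in\Theta,
\]
then, for all $n$ and $d$,
\[
\delta\bigl(\cP^{(\kappa+\eps)n},\cQ^n\bigr)\lesssim\sqrt n\,\Bigl(\frac dn\Bigr)^{s/2}.
\]
\end{theorem}

The bound tends to zero if and only if $d=o(n^{1-1/s})$. For $d=n^\alpha$ this is the condition $s>\frac1{1-\alpha}$. The ratio $\kappa$ of sample sizes cannot be improved, even in fixed dimension, as two-point testing problems show.

Taking one of the two models to be Gaussian gives a high-dimensional form of asymptotic normality of experiments. In the next statement, the models depend on $n$.

\begin{corollary}\label{cor:gauss}
Let $\cP$ be $s$-regular and satisfy Assumption \ref{as}, and let $d=o(n^{1-1/s})$. Let $\cG$ be one of the following models:
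\begin{enumerate}
\item[(i)] the function $2\sqrt{p_\theta}$ observed in standard Gaussian white noise, provided that \eqref{ident} holds;
\item[(ii)] the shift model $\{\cN(\theta,I_0^{-1}):\theta\in\Theta\}$, provided that $\sup_{\theta\in\Theta}\|I_\cP(\theta)-I_0\|\to0$.
\end{enumerate}
Then there is a sequence $\eps_n\to0$ such that
\[
\delta\bigl(\cP^{(1+\eps_n)n},\cG^n\bigr)\to0\qquad\text{and}\qquad\delta\bigl(\cG^{(1+\eps_n)n},\cP^n\bigr)\to0 .
\]
\end{corollary}

We now turn to normal approximation of estimators. The estimators in the next two theorems are randomized.

\begin{theorem}\label{th:est}
Let $\cP$ be $s$-regular and satisfy Assumption \ref{as}, and let $\eps>0$. Let $\Sigma$ be a symmetric matrix-valued function with $C^{s-1}$-norm at most $K$ on the $K^{-1}$-neighborhood of $\Theta$. Suppose that $\Sigma(\theta)\succeq(1+\eps)I_\cP(\theta)^{-1}$ on $\Theta$. Then there is an estimator $\hat\theta$ based on $n$ observations such that
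\[
\sup_{\theta\in\Theta}\TV\Bigl({\rm Law}_\theta\bigl(\sqrt n(\hat\theta-\theta)\bigr),\ \cN(0,\Sigma(\theta))\Bigr)\lesssim\sqrt n\,\Bigl(\frac dn\Bigr)^{s/2}.
\]
\end{theorem}

For a mean vector, no parametric model is needed.

\begin{theorem}\label{th:mean}
Let $\alpha\in(0,1)$, $\eps,A>0$ and $d\le n^\alpha$. Let $\mathcal M$ be the class of all distributions $P$ on $\R^d$ with covariance $\preceq I_d$ under which $X-\E_PX$ is tame with given constants. There is an estimator $\hat\vartheta$ based on $n$ i.i.d.\ copies of $X$ such that
\[
\sup_{P\in\mathcal M}\TV\Bigl({\rm Law}_P\bigl(\sqrt n(\hat\vartheta-\E_PX)\bigr),\ \cN(0,(1+\eps)I_d)\Bigr)\lesssim n^{-A}.
\]
\end{theorem}

The last theorem shows that the rate in Theorem \ref{th:main} is sharp for $d\ge C\log n$, with $C$ a large constant, and that one cannot take $\eps=0$.

\begin{theorem}\label{th:lower}
Let $\Theta=\R^d$ and $\cG=\{\cN(\theta,I_d)\}$.
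\begin{enumerate}
\item[(i)] For all $s>1$ and $L\ge1$ there is $c>0$ with the following property. For all $d\le n$, there is a function $f$ with $\|f\|_{C^s}\le1$ such that the model $\cQ=\{\cN(f(\theta),1)\}$ satisfies
\[
\delta(\cG^{Ln},\cQ^n)\ge c\,\bigl(\sqrt n\,(d/n)^{s/2}\wedge1\bigr)-e^{-d/4}.
\]
This model is $s$-regular and $I_\cQ\preceq I_\cG$.
\item[(ii)] Let $P_\theta$ be the law of $(U,\la U,\theta\ra+\xi)$, where $U\sim\cN(0,I_d)$ and $\xi\sim\cN(0,1)$ are independent. This model is $s$-regular for every $s$, it satisfies Assumption \ref{as}, and $I_\cP=I_\cG$. If $d\le n/2$ and $d/n^{2/3}\to\infty$, then $\delta(\cP^n,\cG^n)\to1$.
\end{enumerate}
\end{theorem}

\subsection{Examples and applications}\label{sec:ex}

\subsubsection{Regular models}

Let $m\ge2$. Suppose that $\log p_\theta(y)$ is $m$ times continuously differentiable in $\theta$ on the $K^{-1}$-neighborhood of $\Theta$. Suppose also that its derivatives of orders $1,\dots,m$ are tame under $P_\theta$, uniformly on this neighborhood. Then the model is $m$-regular. Indeed, $\partial_t^k\sqrt{p_{\theta+tu}}$ equals $\sqrt{p_{\theta+tu}}$ times a polynomial in the directional derivatives of the log-density. The claim follows from Taylor's formula with integral remainder and Minkowski's inequality.

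\emph{Exponential families.} For $p_\theta(x)\propto e^{\la\theta,x\ra}$, the derivatives of the log-density are $X-\E_\theta X$ and, up to sign, the cumulant tensors of $X$. So the model is $s$-regular for every $s$ as soon as $X-\E_\theta X$ is uniformly tame. If the covariance is bounded from below and $\Theta$ is convex, the map $\theta\mapsto\E_\theta X$ is strongly monotone, and matching it to the sample mean verifies Assumption \ref{as}. The results then hold for all $\alpha<1$. By Borell's lemma, this covers log-concave families with bounded covariance, as considered in \cite{K22}. It also covers discrete families with dependent coordinates and uniformly subexponential projections.

\emph{Location families.} For $p_\theta(x)=e^{-V(x-\theta)}$, it suffices that the derivatives of $V$ at a random point with density $e^{-V}$ be tame. Convexity of $V$ is not required.

\emph{Nonlinear Gaussian models.} Let an element $\phi(\theta)$ of a separable Hilbert space be observed in standard white noise. Suppose that $\phi(\theta+h)=\phi(\theta)+\pi(h)+O(\|h\|^s)$, where $\pi$ is a polynomial with bounded degree and coefficients, and $\pi(0)=0$. Then the model is $s$-regular at $\theta$, with information $\pi'(0)^*\pi'(0)$. Indeed, the Hellinger distance between the shifts by $a$ and $b$ is at most $\|a-b\|/2$. We may therefore replace $\phi(\theta+h)$ by $\phi(\theta)+\pi(h)$ and apply the criterion above.

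\subsubsection{Transfer of risk bounds}

Let $R(\cdot)$ denote the minimax risk, over randomized procedures, for a loss with values in $[0,1]$. In the setting of Corollary \ref{cor:gauss}, Theorem \ref{th:main} gives, for every fixed $\eps\in(0,1)$,
\[
R\bigl(\cG^{(1+\eps)n}\bigr)-o(1)\le R(\cP^n)\le R\bigl(\cG^{(1-\eps)n}\bigr)+o(1),
\]
uniformly over all losses and all subsets of $\Theta$. This applies to individual functionals, smooth or not, to vector-valued targets, and to parameter sets with sparsity or shape constraints. Gaussian rates in probability and their exact constants carry over whenever they are stable under a change of $n$ by a factor $1+o(1)$.

For example, in case (ii), let $d\to\infty$ and let $\Theta$ contain the ball of radius $\sqrt{d/n}$ around $\theta_0$. Consider testing $\theta=\theta_0$ against $n\la I_0(\theta-\theta_0),\theta-\theta_0\ra\ge t\sqrt{2d}$. In $\cG^n$ the chi-square test is minimax, and the smallest sum of the two error probabilities tends to $2\Phi(-t/2)$, where $\Phi$ is the standard normal distribution function. The same limit therefore holds in $\cP^n$.

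The threshold of \cite{KZ,K22} corresponds to the one-dimensional target $\cQ=\{\cN(f(\theta),\sigma^2)\}$ with $f\in C^s$. For this target, $I_\cQ\preceq I_\cP$ is the Cram\'er--Rao inequality $\sigma^2\ge\la I_\cP^{-1}f',f'\ra$.

\begin{remark}
The results concern bounded losses, and we do not determine the best sequence $\eps_n$. Tameness excludes models whose scores have very sparse projections, such as the multinomial model with $d$ equally likely cells.
\end{remark}

\subsection{Outline of the proofs: bias reduction for the likelihood}

Let $X\sim\cN(h,I_d/N)$ and let $q_h$ be the density of the target model. A kernel with density $k(x,\by)$ turns $X$ into a sample $\by=(y_1,\dots,y_n)$ from $q_h$ exactly when $k(X,\by)$ is an unbiased estimator of the likelihood $\prod_jq_h(y_j)$. As in \cite{KZ,K22}, one has to invert the operator $g\mapsto\E_hg(X)$, which here is $e^{\Delta/2N}$. The Neumann series used in those papers is not suitable, because the likelihood varies on the scale $n^{-1/2}$ and $k$ has to be nonnegative.

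We invert the operator in the exponent instead. Writing $k=e^{NW(1,\cdot)}$ leads to the equation
\begin{equation}\label{HJ}
\cH W:=\partial_tW+\frac12\|\nabla W\|^2+\frac1{2N}\Delta W=0,\qquad W(0,x)=\frac1N\sum_{j=1}^n\log q_x(y_j).
\end{equation}
With unit Fisher information, the quadratic part of the solution blows up at time $N/n$. This is why we need $N\ge(1+\eps)n$. The equation is ill-posed, but a bounded number of Picard iterations makes its residual smaller than any given power of $n$. The iterates are contractions of dependent random tensors, and Section \ref{sec:diag} bounds them. In Section \ref{sec:kernels}, a supermartingale in the sample size controls the mass of $k$ in $\by$, and Girsanov's theorem controls its mass in $x$. The same two inequalities, applied to a Poisson sample, give a kernel in the opposite direction.

Several ingredients have precedents. Reductions between models through unbiased signed kernels are developed in \cite{LBP}. Expansions in the exponent, in powers of $d/n$, are obtained for Laplace integrals in \cite{KK}. The process in Lemma \ref{lem:girs} approximates a F\"ollmer process \cite{Follmer}. Graph bounds for sums of products of matrix entries appear in \cite{MS}. The test functions in Theorem \ref{th:lower}(i) follow the construction in \cite{Nem,KZ}.

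\section{Moment bounds for tensor diagrams}\label{sec:diag}

In this section and the next, $\eps,\gamma,A>0$ are fixed, and
\begin{equation}\label{setting}
N:=(1+\eps)n,\qquad\rho:=n^{-\gamma},\qquad\eta:=n^{-A},\qquad d\le\rho^4n .
\end{equation}
We may assume that $n$ exceeds any given constant. Let $\mu,\nu$ be probability measures on a space $\cY$. ``Tame'' will mean tame under both of them. Let $\bY=(Y_1,\dots,Y_n)\sim\mu^n$.

\subsection{Diagrams and their orders}

We consider polynomials in $x\in\R^d$ whose coefficients depend on $y_1,\dots,y_n\in\cY$ and possibly on one more variable $y\in\cY$.

A \emph{diagram} $G$ consists of a bounded number of vertices, each carrying a tensor of bounded order (order zero is allowed). Some arguments of these tensors are joined in pairs by \emph{edges}, with loops and multiple edges allowed. The other arguments are called \emph{legs}. The value $G(x)$ is obtained by inserting $x$ in every leg and contracting along every edge. There are three types of vertices:
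\begin{itemize}
\item a \emph{deterministic} vertex carries a fixed tensor of bounded norm;
\item an \emph{empirical} vertex carries $N^{-1}\sum_{j\in J}(T(y_j)-\mu T)$, with $T$ tame and $J\subset\{1,\dots,n\}$;
\item a \emph{marked} vertex carries $T(y)$, with $T$ tame.
\end{itemize}
Here $\mu T:=\int T\,d\mu$, and different vertices may have different $T$ and $J$. A diagram has at most one marked vertex.

Let $l(G)$ be the number of legs and $e(G)$ the number of empirical vertices. Let $b(G)$ be the cycle rank of the graph, that is, the number of edges outside a spanning forest. The \emph{weight} of $G$ is
\[
\omega(G):=d^{\,b(G)}\rho^{\,l(G)+2e(G)}.
\]
We write $F\in\cO_r^*$ if $F$ is a sum of a bounded number of terms $c\,G$ with $|c|\,\omega(G)\lesssim\rho^r$, or an average of such sums over a parameter in a cube $[0,1]^k$. We write $F\in\cO_r$ if no marked vertices occur. As with the usual $O$-notation, all bounds are uniform in $n$, $d$ and any other indices present. The classes decrease in $r$. They are preserved by taking homogeneous components in $x$.

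\begin{lemma}\label{lem:mom}
Let $F\in\cO_r^*$. Substitute $y_j=Y_j$ for all $j$, and $y=Y_i$ for some $i$. Then $\|F(0)\|_{L_p}\lesssim_p\rho^r$ for all $p\ge1$.
\end{lemma}

\begin{proof}
First consider a graph without legs whose vertices carry fixed tensors $T_v$. We claim that its value is at most
\begin{equation}\label{detbound}
d^{\,b(G)}\prod_v\|T_v\|
\end{equation}
in absolute value. For a forest, remove the leaves one at a time: a leaf is a vector, and inserting it in the adjacent tensor gives a tensor whose norm is at most the product of the two norms. In general, write each edge outside a spanning forest as a sum over an orthonormal basis. This produces $d^{\,b(G)}$ forests and proves \eqref{detbound}.

It suffices to prove that $\E\,G^p\lesssim_p\omega(G)^p$ for a diagram $G$ without legs and for even $p$. The power $G^p$ is the value of $p$ disjoint copies of $G$. If there are marked vertices, merge them into one vertex carrying their tensor product. This tensor is tame. No cycle is created, since the merged vertices lie in different components. The resulting graph has cycle rank $p\,b(G)$ and has $p\,e(G)$ empirical vertices.

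By the moment--cumulant formula, the expected value is a sum over the partitions $\Pi$ of the set of random vertices. In the term indexed by $\Pi$, each block $B$ is merged into one vertex, which carries the joint cumulant tensor of its members. Cumulants are multilinear and vanish when their arguments split into two independent groups. Hence a block of empirical vertices gives at most $n$ terms, each with the factor $N^{-|B|}$. A block containing the marked vertex gives at most one term, namely $j=i$, with the factor $N^{1-|B|}$. Inserting unit vectors and using tameness, we see that in both cases the cumulant tensor has norm $O(N^{1-|B|})$.

Merging a block increases the cycle rank by at most $|B|-1$. By \eqref{detbound}, the term indexed by $\Pi$ is therefore
\[
O\bigl(d^{\,p\,b(G)}(d/N)^{q}\bigr),\qquad q:=\sum_{B\in\Pi}(|B|-1).
\]
Empirical vertices are centered, so the term vanishes if one of them forms a block by itself. Otherwise $q\ge p\,e(G)/2$. Since $d/N\le\rho^4$, the claim follows.
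\end{proof}

\subsection{Operations on diagrams}

The operators $\nabla$ and $\Delta$ act in the variable $x$.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item[(a)] $\cO_r\cdot\cO_q\subset\cO_{r+q}$ and $\cO_r^*\cdot\cO_q^*\subset\cO^*_{r+q}$.
\item[(b)] The operator $N^{-1}\Delta$ maps $\cO_r$ into $\cO_{r+2}$ and $\cO^*_r$ into $\cO^*_{r+2}$.
\item[(c)] If $F\in\cO_r$ and $F'\in\cO_q$, then $\la\nabla F,\nabla F'\ra\in\cO_{r+q-2}$. If $F\in\cO_r$ and $F'\in\cO_q^*$, then $\la\nabla F,\nabla F'\ra\in\cO^*_{r+q-2}$.
\item[(d)] If $F\in\cO_r^*$ and $F'\in\cO_q^*$, then $N^{-1}\la\nabla F,\nabla F'\ra\in\cO^*_{r+q+2}$.
\item[(e)] Integration with respect to $\nu(dy)$ maps $\cO_r^*$ into $\cO_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take the disjoint union of two diagrams and merge their marked vertices, if there are two. Cycle ranks add, so weights multiply.

(b) The Laplacian is a sum over the ways of joining two legs into an edge. Each of them multiplies the weight by at most $d\rho^{-2}\le N\rho^2$.

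(c) Here a leg of one diagram is joined to a leg of the other. No cycle is created, and two legs disappear.

(d) Use (a), (b) and the identity $2\la\nabla F,\nabla F'\ra=\Delta(FF')-F\Delta F'-F'\Delta F$.

(e) The marked vertex becomes a deterministic one.
\end{proof}

We say that a vector $X=X(y_1,\dots,y_n)$ \emph{has order $q$} if $\la X,x\ra\in\cO_{q+1}$. A fixed vector of norm $O(\rho^q)$ has order $q$. If $X$ has order $q$, then $\|X\|^2\in\cO_{2q}$ by (c).

\begin{lemma}\label{lem:sub}
Let $X,X'$ have order $1$. The map $F\mapsto F(X+\cdot)$ preserves $\cO_r$ and $\cO_r^*$. If $F\in\cO_3$, then $\nabla F(X)$ has order $2$. If, in addition, $X-X'$ has order $q$, then $\nabla F(X)-\nabla F(X')$ has order $q+1$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:alg}(c), the operator $\la X,\nabla\ra$ preserves both classes. The first claim follows from the finite Taylor expansion $F(X+\cdot)=\sum_k\la X,\nabla\ra^kF/k!$. The second follows by taking the linear component. For the third, take the linear component of
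\[
F(X+x)-F(X'+x)=\int_0^1\la X-X',\nabla F\ra\bigl(\tau X+(1-\tau)X'+x\bigr)\,d\tau\in\cO_{q+2}.\qedhere
\]
\end{proof}

We also need to follow the effect of one more observation. Let $F=(F_i)_{0\le i\le n}$ be a sequence in which $F_i$ depends only on $x$ and $y_1,\dots,y_i$. For $i\ge1$, put
\[
DF_i:=N\bigl(F_i(x;y_1,\dots,y_{i-1},y)-F_{i-1}(x;y_1,\dots,y_{i-1})\bigr).
\]
We write $F\in\cS_r$ if $F_i\in\cO_r$ and $DF_i\in\cO^*_{r-2}$, uniformly in $i$. Let $\lambda_i:=i/N$, so that $0\le\lambda_i\le(1+\eps)^{-1}$.

\begin{lemma}\label{lem:seq}
Let $F\in\cS_r$ and $F'\in\cS_q$. Then $\la\nabla F,\nabla F'\ra\in\cS_{r+q-2}$ and $N^{-1}\Delta F\in\cS_{r+2}$. The class $\cS_r$ is preserved by taking homogeneous components, and by multiplying $F_i$ by $c(\lambda_i)$, where $c$ is a bounded function with a bounded Lipschitz constant.
\end{lemma}

\begin{proof}
The operator $D$ commutes with $\Delta$ and with taking homogeneous components. Moreover,
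\begin{align*}
D\la\nabla F,\nabla F'\ra_i&=\la\nabla DF_i,\nabla F'_{i-1}\ra+\la\nabla F_{i-1},\nabla DF'_i\ra+N^{-1}\la\nabla DF_i,\nabla DF_i'\ra,\\
D(cF)_i&=c(\lambda_i)DF_i+N\bigl(c(\lambda_i)-c(\lambda_{i-1})\bigr)F_{i-1}.
\end{align*}
It remains to apply Lemma \ref{lem:alg}.
\end{proof}

\section{Construction of the Markov kernels}\label{sec:kernels}

Fix an even integer $M\ge2(A+1)/\gamma$, so that $n\rho^{M/2}\le\eta$. Let $\Gamma_h:=\cN(h,I_d/N)$. Let $\ell(x,y)=\sum_{k=1}^ML_k(y)[x,\dots,x]$ be a tame polynomial such that
\begin{equation}\label{means}
\|\mu L_1\|\lesssim\rho^2,\qquad\|\mu L_2+I_d/2\|\lesssim\rho^2 .
\end{equation}

\subsection{Approximate inversion of the heat flow}

For $t\in[0,1]$, define
\[
a_i(t):=\frac{\lambda_i}{1-\lambda_it},\qquad W_i^\circ(t,x):=-\frac{a_i(t)}2\|x\|^2-\frac d{2N}\log(1-\lambda_it).
\]
Since $a_i'=a_i^2$, we have $\cH W_i^\circ=0$, with $\cH$ as in \eqref{HJ}. Also, $DW_i^\circ\in\cO_2$.

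A sequence $W_i(t,x;y_1,\dots,y_i)$, $0\le i\le n$, will be called an \emph{approximate solution for $\ell$} if, uniformly in $t$,
\[
W_0=0,\qquad W_i(0,x)=\frac1N\sum_{j\le i}\ell(x,y_j),\qquad V:=W-W^\circ\in\cS_3,\qquad\cH W\in\cS_{M+3}.
\]
We also require $W_i$ to be a polynomial in $x$ and in the entries of the tensors $L_k(y_j)$, with coefficients smooth in $t$. This justifies the differentiations under the integral sign below.

\begin{lemma}\label{lem:exist}
There is an approximate solution for $\ell$ that does not depend on $\mu$ and $\nu$.
\end{lemma}

\begin{proof}
Define
\[
(\mathcal U_iF)(t,x):=F\Bigl(\frac x{1-\lambda_it}\Bigr),\qquad(\mathcal J_iF)(t,x):=\int_0^tF\Bigl(\tau,\frac{1-\lambda_i\tau}{1-\lambda_it}\,x\Bigr)d\tau .
\]
By the method of characteristics,
\begin{equation}\label{duhamel}
\partial_tg-a_i\la x,\nabla g\ra=F\quad\Longleftrightarrow\quad g=\mathcal U_i\,g(0,\cdot)+\mathcal J_iF .
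\end{equation}
On a homogeneous component, these operators multiply by a bounded Lipschitz function of $\lambda_i$, and $\mathcal J_i$ then integrates over $\tau$. Hence they preserve the classes $\cO_r$ and $\cS_r$.

Let $R_i(x):=N^{-1}\sum_{j\le i}\ell(x,y_j)+\lambda_i\|x\|^2/2$. Then
\[
R_i(x)=\sum_{k\ge1}\frac1N\sum_{j\le i}\bigl(L_k(y_j)-\mu L_k\bigr)[x^{\otimes k}]
+\lambda_i\Bigl(\mu L_1[x]+(\mu L_2+I_d/2)[x^{\otimes2}]+\sum_{k\ge3}\mu L_k[x^{\otimes k}]\Bigr).
\]
By \eqref{means}, $R_i\in\cO_3$. Since $DR_i=\ell(x,y)+\|x\|^2/2\in\cO_1^*$, we have $R\in\cS_3$.

Put $\Lambda(V):=\frac12\|\nabla V\|^2+\frac1{2N}\Delta V$, so that
\[
\cH(W^\circ+V)=\partial_tV-a\la x,\nabla V\ra+\Lambda(V).
\]
Define $V^{(0)}:=0$ and $V^{(k+1)}:=\mathcal UR-\mathcal J\Lambda(V^{(k)})$. If $V,V'\in\cS_3$ and $V-V'\in\cS_r$, Lemma \ref{lem:seq} gives
\[
\Lambda(V)-\Lambda(V')=\tfrac12\la\nabla(V+V'),\nabla(V-V')\ra+\tfrac1{2N}\Delta(V-V')\in\cS_{r+1}.
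\]
By induction, $V^{(k)}\in\cS_3$ and $V^{(k)}-V^{(k-1)}\in\cS_{k+2}$. Set $W:=W^\circ+V^{(M)}$. By \eqref{duhamel},
\[
\cH W=\Lambda(V^{(M)})-\Lambda(V^{(M-1)})\in\cS_{M+3}.
\]
The other requirements are immediate. The definition of $W$ involves neither $\mu$ nor $\nu$.
\end{proof}

\subsection{Two bounds on the mass of the kernel}

Let $e_M(z):=\sum_{k=0}^Mz^k/k!$. Since $M$ is even, $e_M>0$ on $\R$. Condition \eqref{bartlett} below says that $\ell$ satisfies the Bartlett identities up to order $M$.

\begin{lemma}\label{lem:norm}
Let $W$ be an approximate solution for $\ell$. Suppose that
\begin{equation}\label{bartlett}
\int e_M(\ell(x,y))\,\nu(dy)-1\quad\text{has no terms of degree at most $M$ in $x$.}
\end{equation}
Then there is a set $\cE\subset\R^d\times\cY^n$, determined by $W$ and $\nu$, such that
\begin{equation}\label{mass}
\int 1_\cE(x,\by)\,e^{NW_n(1,x;\by)}\,\nu^n(d\by)\le e^{2\eta}\quad\text{for every }x\in\R^d,
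\end{equation}
and $\Prob\{(X(\bY),\bY)\notin\cE\}\lesssim\eta$ for every vector $X$ of order $1$.
\end{lemma}

\begin{proof}
Let $w_i:=DW_i\in\cO_1^*$ and $g_i:=\int e_M(w_i)\,\nu(dy)-1\in\cO_1$. We first show that
\begin{equation}\label{gsmall}
g_i\in\cO_{M+1}.
\end{equation}
Consider the linear operator $\mathcal L_i:=\partial_t+\la\nabla W_{i-1},\nabla\ra+\frac1{2N}\Delta$, which does not involve $y$. Expanding $\cH(W_{i-1}+w_i/N)$ gives
\[
\mathcal L_iw_i+\frac1{2N}\|\nabla w_i\|^2=D(\cH W)_i\in\cO^*_{M+1}.
\]
By the chain rule and Lemma \ref{lem:alg}(a),(d),
\[
\mathcal L_i\,e_M(w_i)=e_{M-1}(w_i)\,D(\cH W)_i-\frac{w_i^{M-1}}{(M-1)!}\,\frac{\|\nabla w_i\|^2}{2N}\in\cO_{M+1}^* .
\]
Integrating over $y$, we get $\mathcal L_ig_i\in\cO_{M+1}$. Since $w_i(0,x)=\ell(x,y)$, condition \eqref{bartlett} gives $g_i(0,\cdot)\in\cO_{M+1}$. By \eqref{duhamel},
\[
g_i=\mathcal U_{i-1}\,g_i(0,\cdot)+\mathcal J_{i-1}\Bigl(\mathcal L_ig_i-\la\nabla V_{i-1},\nabla g_i\ra-\frac1{2N}\Delta g_i\Bigr).
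\]
If $g_i\in\cO_r$ with $r\le M$, the right-hand side belongs to $\cO_{r+1}$. After $M$ steps we obtain \eqref{gsmall}.

Let $\cE$ be the set of all $(x,\by)$ such that, for every $i=1,\dots,n$,
\[
|w_i(1,x;y_1,\dots,y_{i-1},y_i)|\le\rho^{1/2}\quad\text{and}\quad g_i(1,x;y_1,\dots,y_{i-1})\le\rho^{M/2}.
\]
For $|z|\le\rho^{1/2}$ we have $e^z\le e_M(z)+\rho^{M/2}$. Since $e_M>0$, it follows that, at $t=1$,
\[
1\{g_i\le\rho^{M/2}\}\int e^{w_i}\,1\{|w_i|\le\rho^{1/2}\}\,\nu(dy_i)\le1+2\rho^{M/2}.
\]
Now $NW_n=\sum_iw_i$, with $y=y_i$ in the $i$-th term. Integrating over $y_n,y_{n-1},\dots,y_1$ in this order bounds the integral in \eqref{mass} by $(1+2\rho^{M/2})^n\le e^{2\eta}$.

Finally, let $X$ have order $1$. Lemmas \ref{lem:sub} and \ref{lem:mom} give $\|w_i(1,X)\|_{L_p}\lesssim_p\rho$ and $\|g_i(1,X)\|_{L_p}\lesssim_p\rho^{M+1}$. Markov's inequality with $p=M$ and a union bound give $\Prob\{(X,\bY)\notin\cE\}\lesssim n\rho^{M/2}\le\eta$.
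\end{proof}

Let $B$ be a standard Brownian motion in $\R^d$, independent of $\bY$.

\begin{lemma}\label{lem:girs}
Let $W$ be an approximate solution for $\ell$, and let $\|h\|\le\rho^2$. There is a random vector $X=X(\bY,B)$, determined by $W$ and $h$, with the following properties.
\begin{enumerate}
\item[(a)] There is an event $\Omega_0\in\sigma(B)$ with $\Prob(\Omega_0^c)\lesssim\eta$ such that $X(\cdot,B)$ has order $1$, uniformly on $\Omega_0$.
\item[(b)] There is an event $\Omega_1$ with $\Prob(\Omega_1^c)\lesssim\eta$ such that, for all measurable $\varphi\ge0$,
\[
\E\,\varphi(X,\bY)1_{\Omega_1}\le e^{3\eta}\iint\varphi(x,\by)\exp\Bigl\{NW_n(1,x;\by)-\sum_{j=1}^n\ell(h,y_j)\Bigr\}\Gamma_h(dx)\,\mu^n(d\by).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $i=n$. Define
\[
X_t^{(0)}:=(1-\lambda t)\Bigl(h+\frac1{\sqrt N}\int_0^t\frac{dB_\tau}{1-\lambda\tau}\Bigr),\qquad
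X_t^{(k+1)}:=X_t^{(0)}+\int_0^t\frac{1-\lambda t}{1-\lambda\tau}\,\nabla V(\tau,X^{(k)}_\tau)\,d\tau .
\]
Put $X_t:=X_t^{(M)}$ and $X:=X_1$. Then $X_0=h$ and
\[
dX_t=\beta_t\,dt+N^{-1/2}dB_t,\qquad\beta_t:=-a(t)X_t+\nabla V(t,X_t^{(M-1)}).
\]
The error in the drift is
\[
r_t:=\nabla W(t,X_t)-\beta_t=\nabla V(t,X_t^{(M)})-\nabla V(t,X_t^{(M-1)}).
\]

Let $\Omega_0:=\{\sup_{t\le1}\|X_t^{(0)}\|\le\rho\}$. By Doob's inequality, the $L_p$-norm of this supremum is $\lesssim_p\|h\|+\sqrt{d/N}\lesssim\rho^2$. Hence $\Prob(\Omega_0^c)\lesssim\eta$. Fix a path $B$ in $\Omega_0$. Then $X_t^{(0)}$ is a fixed vector of order $1$. By Lemma \ref{lem:sub} and induction, $X_t^{(k)}$ has order $1$ and $X_t^{(k)}-X_t^{(k-1)}$ has order $k+1$. This proves (a) and shows that $r_t$ has order $M+2$. By Lemmas \ref{lem:sub} and \ref{lem:mom},
\begin{equation}\label{errors}
\E\,1_{\Omega_0}N\!\int_0^1\!|\cH W(t,X_t)|\,dt\lesssim n\rho^M\le\eta^2,\qquad
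\E\,1_{\Omega_0}N\!\int_0^1\!\|r_t\|^2dt\lesssim n\rho^{2M}\le\eta^4 .
\end{equation}

Now condition on $\bY$. It\^o's formula gives
\begin{equation}\label{ito}
NW(1,X)-NW(0,h)=\Xi+\mathcal R,
\end{equation}
where
\begin{align*}
\Xi&:=\sqrt N\int_0^1\la\beta_t,dB_t\ra+\frac N2\int_0^1\|\beta_t\|^2dt,\\
\mathcal R&:=N\int_0^1\Bigl(\cH W(t,X_t)-\frac12\|r_t\|^2\Bigr)dt+\sqrt N\int_0^1\la r_t,dB_t\ra .
\end{align*}
By \eqref{errors} and Markov's inequality, outside an event of probability $O(\eta)$ we have $N\int|\cH W|\,dt\le\eta$ and $N\int\|r_t\|^2dt\le\eta^3$. Stop the last stochastic integral when its quadratic variation exceeds $\eta^3$. By Chebyshev's inequality, the stopped integral exceeds $\eta$ in absolute value with probability at most $\eta$. Hence $\Omega_1:=\{|\mathcal R|\le3\eta\}$ satisfies $\Prob(\Omega_1^c)\lesssim\eta$.

Girsanov's theorem gives
\[
\E\bigl[e^{-\Xi}\psi(X)\mid\bY\bigr]\le\int\psi\,d\Gamma_h\quad\text{for all }\psi\ge0 .
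\]
No integrability condition is needed for this inequality. Indeed, equality holds if the drift is set to zero from the first time $\|\beta_t\|\ge k$. Restrict the expectation to the event that this time exceeds $1$, and let $k\to\infty$.

By \eqref{ito}, $1\le e^{3\eta}e^{-\Xi}e^{NW(1,X)-NW(0,h)}$ on $\Omega_1$. Claim (b) follows by taking $\psi(x)=\varphi(x,\bY)e^{NW(1,x)-NW(0,h)}$ and integrating over $\bY$.
\end{proof}

\subsection{From a Gaussian vector to a sample}

For a polynomial $S$ that is tame under $\nu$, define the probability measures
\begin{equation}\label{polymodel}
\nu^S_h(dy):=\frac{(1+S(h,y))^2}{Z(h)}\,\nu(dy),\qquad Z(h):=\int(1+S(h,y))^2\nu(dy).
\end{equation}
The function $Z$ is a polynomial with bounded coefficients and $Z(0)=1$.

\begin{proposition}\label{prop:A}
Assume \eqref{setting}. Let $S$ be tame under $\nu$, with $\nu S_1=0$ and $4\nu(S_1\otimes S_1)\preceq I_d$. Then there is a Markov kernel $\cK$ such that
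\[
\sup_{\|h\|\le\rho^2}\TV\bigl(\cK\Gamma_h,(\nu_h^S)^n\bigr)\lesssim\eta .
\]
\end{proposition}

\begin{proof}
We may assume that $4\nu(S_1\otimes S_1)=I_d$. Otherwise, adjoin to $y$ an independent variable $z\sim\cN(0,I_d-4\nu(S_1\otimes S_1))$ and replace $1+S$ by $(1+S)(1+\la h,z\ra/2)$. The original measure $\nu_h^S$ is a marginal of the new one.

Let $\ell(x,y)$ be the Taylor polynomial of degree $M$, at $x=0$, of $2\log(1+S(x,y))-\log Z(x)$. It is tame under $\nu$, and $L_1=2S_1$. The functions $e_M(\ell)$ and $(1+S)^2/Z$ have the same Taylor coefficients up to degree $M$. Hence \eqref{bartlett} holds. Its terms of degrees one and two give $\nu L_1=0$ and $\nu L_2=-I_d/2$.

Fix $h$ with $\|h\|\le\rho^2$. Put
\[
C_h:=\bigl\{y:|S_k(y)[h^{\otimes k}]|\le\rho^k\text{ for all }k\bigr\},\qquad\mu:=\nu_h^S(\,\cdot\mid C_h).
\]
Since $\|S_k[h^{\otimes k}]\|_{L_p(\nu)}\lesssim_p\rho^{2k}$, we have $\nu(C_h^c)\lesssim_p\rho^p$ for every $p$. By the Cauchy--Schwarz inequality, the same is true of $\nu_h^S(C_h^c)$. Therefore
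\[
\TV\bigl(\mu^n,(\nu_h^S)^n\bigr)\lesssim\eta,\qquad\frac{d\mu}{d\nu}\le2,\qquad\Bigl\|\frac{d\mu}{d\nu}-1\Bigr\|_{L_2(\nu)}\lesssim\rho^2 .
\]
The last two bounds show that $\ell$ is tame under $\mu$ and that \eqref{means} holds.

For $y\in C_h$, the function $\tau\mapsto2\log(1+S(\tau h,y))-\log Z(\tau h)$ is analytic and bounded in a complex disc of radius $c/\rho$. Its Taylor remainder at $\tau=1$ is thus $O(\rho^{M+1})$. It follows that $d\mu/d\nu\le\exp\{\ell(h,y)+O(\rho^{M+1})\}$, and so
\begin{equation}\label{dom}
\exp\Bigl\{-\sum_j\ell(h,y_j)\Bigr\}\mu^n(d\by)\le e^{O(\eta)}\nu^n(d\by).
\end{equation}

Take $W$ from Lemma \ref{lem:exist} and $\cE$ from Lemma \ref{lem:norm}. Neither depends on $h$. By \eqref{mass}, the measure
\[
e^{-2\eta}\,1_\cE(x,\by)\,e^{NW_n(1,x;\by)}\,\nu^n(d\by)
\]
has mass at most one. Define $\cK(x,\cdot)$ by putting the missing mass at a fixed point. Let $X$ be as in Lemma \ref{lem:girs}. By part (a) of that lemma and Lemma \ref{lem:norm}, $\Prob\{(X,\bY)\notin\cE\}\lesssim\eta$. By part (b) and \eqref{dom}, for every measurable $C\subset\cY^n$,
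\[
\mu^n(C)\le\E\,1_C(\bY)1_\cE(X,\bY)1_{\Omega_1}+O(\eta)\le e^{O(\eta)}(\cK\Gamma_h)(C)+O(\eta).
\]
Hence $\TV(\cK\Gamma_h,\mu^n)\lesssim\eta$, which proves the proposition.
\end{proof}

\subsection{From a sample to a Gaussian vector}

\begin{proposition}\label{prop:B}
Assume \eqref{setting}. There is a Markov kernel $\cK$ with the following property. If $P$ is the law of a tame random vector $\zeta\in\R^d$ such that $\|\E\zeta\|\le\rho^2$ and $\|\E\zeta\otimes\zeta-I_d\|\le\rho^2$, then
\[
\TV\Bigl(\cK P^{\lceil N\rceil},\ \cN\Bigl(\E\zeta,\frac{1+\eps}nI_d\Bigr)\Bigr)\lesssim\eta .
\]
\end{proposition}

\begin{proof}
Write $\vartheta:=\E\zeta$. Let $\cY$ be the space of finite sequences of vectors. Let $\mu=\nu$ be the law of a sequence of i.i.d.\ copies of $\zeta$ whose length $\pi$ is an independent Poisson variable with mean $1$. From $\lceil N\rceil$ copies of $\zeta$ we can form $\bY\sim\mu^n$, except on an event of probability at most $e^{-cn}$.

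Define
\[
\ell(x,y):=\sum_{\zeta\in y}\sum_{k=1}^M\frac{(-1)^{k-1}}k\la\zeta,x\ra^k,\qquad\ell'(x,y):=\ell(x,y)-\la\vartheta,x\ra .
\]
Both polynomials are tame. Both satisfy \eqref{means}, since $\mu L_1=\vartheta$ and $\mu L_2=-\frac12\E\zeta\otimes\zeta$. Up to degree $M$, the polynomial $e_M(\ell')$ agrees with $e^{-\la\vartheta,x\ra}\prod_{\zeta\in y}(1+\la\zeta,x\ra)$. The component of degree $k$ of the product over $\zeta$ has expectation $\E\binom\pi k\la\vartheta,x\ra^k=\la\vartheta,x\ra^k/k!$. Hence $\ell'$ satisfies \eqref{bartlett}.

Let $W$ be the approximate solution for $\ell$ given by Lemma \ref{lem:exist}. Let $X$ be given by Lemma \ref{lem:girs} with $h=0$. The map $(\bY,B)\mapsto X$ does not depend on $P$. The output of the kernel is $(1+\eps)X$.

To find the law of $X$, put $v_i:=\lambda_i\vartheta$ and
\[
W_i'(t,x):=W_i(t,x+tv_i)-\la v_i,x\ra-\frac t2\|v_i\|^2 .
\]
We claim that $W'$ is an approximate solution for $\ell'$. It has the required initial values, and
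\begin{align*}
\cH W'_i(t,x)&=(\cH W_i)(t,x+tv_i),\\
(W_i'-W_i^\circ)(t,x)&=V_i(t,x+tv_i)-\bigl(1+ta_i(t)\bigr)\Bigl(\la v_i,x\ra+\frac t2\|v_i\|^2\Bigr).
\end{align*}
The constant sequences $\la\vartheta,x\ra$ and $\|\vartheta\|^2$ belong to $\cS_3$. By Lemma \ref{lem:seq}, the shift operator $\sum_k(t\lambda_i)^k\la\vartheta,\nabla\ra^k/k!$ preserves every class $\cS_r$. This proves the claim.

Let $\cE'$ be the set given by Lemma \ref{lem:norm} for $W'$, and let $v:=v_n$. On $\Omega_0$ the vector $X-v$ has order $1$, so $\Prob\{(X-v,\bY)\notin\cE'\}\lesssim\eta$. By the definition of $W'$,
\[
e^{NW_n(1,x)}\,\Gamma_0(dx)=e^{NW'_n(1,x-v)}\,\Gamma_v(dx).
\]
Lemma \ref{lem:girs}(b) and \eqref{mass} now give, for every Borel set $C$,
\begin{align*}
\Prob\{X\in C\}&\le O(\eta)+e^{3\eta}\int_C\int1_{\cE'}(x-v,\by)\,e^{NW_n'(1,x-v;\by)}\,\mu^n(d\by)\,\Gamma_v(dx)\\
&\le O(\eta)+e^{5\eta}\,\Gamma_v(C).
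\end{align*}
Thus the law of $X$ is within $O(\eta)$ of $\Gamma_v$. It remains to note that $(1+\eps)v=\vartheta$ and $(1+\eps)^2/N=(1+\eps)/n$.
\end{proof}

\section{Proofs of the main results}

We first combine the two kernels near a known point.

\begin{proposition}\label{prop:local}
Let $\alpha\in(0,1)$, $\kappa,\eps,A>0$ and $d\le n^\alpha$. Let $\cP$ and $\cQ$ be $s$-regular at $\theta_0\in\Theta$, with $I_\cP(\theta_0)\succeq K^{-1}I_d$ and $I_\cQ(\theta_0)\preceq\kappa I_\cP(\theta_0)$. Then there is a Markov kernel $\cK$ such that, for all $\theta\in\Theta$,
\[
\TV\bigl(\cK P_\theta^{\lceil(\kappa+\eps)n\rceil},Q_\theta^n\bigr)\lesssim\sqrt n\,\bigl(\|\theta-\theta_0\|\wedge1\bigr)^s+n^{-A}.
\]
\end{proposition}

\begin{proof}
The matrix $I_\cP(\theta_0)$ and its inverse are bounded. After a linear change of the parameter, we may assume that $I_\cP(\theta_0)=I_d$. Write $h:=\theta-\theta_0$. We may assume that $n$ is large and $\|h\|\le n^{-1/(2s)}$, since otherwise the bound is trivial. Fix $\gamma>0$ with $4\gamma<\min(1-\alpha,1/s)$.

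Let $S$ and $T$ be the polynomials of $\cP$ and $\cQ$ at $\theta_0$. Let $\bar P_h$ be the measure \eqref{polymodel} built from $S$ and $\nu=P_{\theta_0}$. We will use the following elementary fact: if $q$ is a density and $\|\sqrt q-g\|_{L_2}\le t<1$, then
\begin{equation}\label{normalize}
\bigl\|\sqrt q-|g|/\|g\|_{L_2}\bigr\|_{L_2}\le2t .
\end{equation}
It gives $H(P_\theta,\bar P_h)\lesssim\|h\|^s$. At a cost of $O(\sqrt n\|h\|^s)$ in total variation, we may therefore suppose that the data are drawn from $\bar P_h$.

\emph{Step 1: a Gaussian observation of the mean score.} Let $\zeta:=2S_1$. By the Cauchy--Schwarz inequality, $\zeta$ is tame under $\bar P_h$, and $\|\bar P_h(\zeta\otimes\zeta)-I_d\|\lesssim\|h\|$. Its mean is
\[
\vartheta(h)=Z(h)^{-1}\,\E_{\theta_0}\,\zeta\,\bigl(2S(h,\cdot)+S(h,\cdot)^2\bigr).
\]
Fix an integer $m\ge s$. The expectation above is a vector-valued polynomial with bounded coefficients, and its linear term is $h$. Hence
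\[
\vartheta(h)=h+\psi(h)+O(\|h\|^{m+1}),
\]
where $\psi$ is a polynomial with bounded coefficients and terms of degrees $2,\dots,m$.

Put $\kappa':=\kappa+\eps/2$ and choose $\eps'>0$ with $(1+\eps')^3\kappa'<\kappa+\eps$. Apply Proposition \ref{prop:B} with $\eps'$ in place of $\eps$ and $\lceil(1+\eps')^2\kappa'n\rceil$ in place of $n$. Its conditions hold for large $n$ by the choice of $\gamma$, and it uses at most $(\kappa+\eps)n$ observations. Multiply its output by $\sqrt{\kappa'}$ and add independent Gaussian noise if necessary. We obtain a vector whose law is within $O(n^{-A})$ of
\begin{equation}\label{interm}
\cN\Bigl(z,\frac{I_d}{(1+\eps')n}\Bigr),\qquad z:=\sqrt{\kappa'}\,\vartheta(h).
\end{equation}

\emph{Step 2: a change of parameter.} Define polynomial maps by $\chi_1(\vartheta):=\vartheta$ and $\chi_{k+1}(\vartheta):=\vartheta-\psi(\chi_k(\vartheta))$. On a ball of radius $O(\|h\|)$ around the origin, the Lipschitz constant of $\psi$ is $O(\|h\|)$. By induction, $\|\chi_k(\vartheta(h))-h\|\lesssim\|h\|^{k+1}$ for $k\le m$. The polynomial
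\[
T'(z,y):=T\bigl(\chi_m(z/\sqrt{\kappa'}),y\bigr)
\]
is tame under $\nu:=Q_{\theta_0}$. Its linear coefficient $T_1'=T_1/\sqrt{\kappa'}$ is centered, and $4\nu(T_1'\otimes T_1')\preceq I_d$. For $z$ as in \eqref{interm},
\[
\|T'(z,\cdot)-T(h,\cdot)\|_{L_2(\nu)}\lesssim\|h\|^{m+1}\le\|h\|^s .
\]
By the regularity of $\cQ$ and \eqref{normalize}, $H(Q_\theta,\nu_z^{T'})\lesssim\|h\|^s$.

\emph{Step 3: generation of the sample.} For large $n$, we have $\|z\|\le n^{-2\gamma}$. Proposition \ref{prop:A} maps the law \eqref{interm} to within $O(n^{-A})$ of $(\nu_z^{T'})^n$. This measure is within $O(\sqrt n\|h\|^s)$ of $Q_\theta^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $n$ is large and $d\le n^{1-1/s}$. Use $\lceil\eps n/3\rceil$ observations to compute the estimator $\tilde\theta$ of Assumption \ref{as}. Moving it by at most $1/n$, we may assume that it takes values in a countable subset of $\Theta$, so no measurability questions arise. Given $\tilde\theta=\theta_0$, apply the kernel of Proposition \ref{prop:local}, with $\eps/2$ in place of $\eps$ and $A=s$, to the remaining observations. They are independent of $\tilde\theta$. By convexity of the total variation distance, the error is
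\[
\lesssim\sqrt n\,\E_\theta\bigl(\|\tilde\theta-\theta\|\wedge1\bigr)^s+n^{-s}\lesssim\sqrt n\,(d/n)^{s/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gauss}]
Both versions of $\cG$ are $s$-regular by Section \ref{sec:ex}. In case (i), take $\pi(h)=2S_\theta(h,\cdot)\sqrt{p_\theta}$, which gives $I_\cG=I_\cP$. The Hellinger distances in $\cG$ and $\cP$ are equivalent, so $\cG$ satisfies Assumption \ref{as} by Remark \ref{rem:pilot}. In case (ii), an approximate projection of the sample mean onto $\Theta$ serves as $\tilde\theta_n$.

In both cases, for fixed $\eps>0$ and large $n$, each of the two informations is at most $1+\eps$ times the other. Theorem \ref{th:main} shows that both deficiencies tend to zero with $2\eps$ in place of $\eps_n$. A diagonal argument gives $\eps_n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:est}]
Again let $n$ be large and $d\le n^{1-1/s}$. Put $\kappa:=(1+\eps/4)^{-1}<1$. Use $\lceil(1-\kappa)n/3\rceil$ observations to compute a countably valued preliminary estimator, and condition on its value $\theta_0$. Write $h:=\theta-\theta_0$ and $\Sigma_0:=(1+\eps/2)I_\cP(\theta_0)^{-1}$.

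For $\|h\|\le c$, with $c$ a small constant, the spectrum of $\Sigma(\theta_0+h)-\Sigma_0$ lies in a fixed compact subset of $(0,\infty)$. On such matrices, the binomial series shows that all derivatives of the square root are bounded. Hence
\[
\sigma(h):=\bigl(\Sigma(\theta_0+h)-\Sigma_0\bigr)^{1/2}=\bar\sigma(h)+O(\|h\|^{s-1}),
\]
where $\bar\sigma$ is a matrix polynomial with bounded degree and coefficients.

Draw $\xi\sim\cN(0,I_d)$ and round it to a point $\xi'$ of a countable grid, with $\|\xi-\xi'\|\le n^{-s}$. For a small constant $c'$, we have $\|\xi'\|\le c'\sqrt n$ except with exponentially small probability. Given such a $\xi'$, consider the model
\[
Q_\theta:=\cN\bigl(\theta+n^{-1/2}\bar\sigma(\theta-\theta_0)\xi',\ \Sigma_0\bigr).
\]
It is $s$-regular at $\theta_0$. The derivative of its mean at $\theta_0$ is $I_d+O(c')$, so $I_\cQ(\theta_0)\preceq\kappa I_\cP(\theta_0)$ if $c'$ is small enough. Apply Proposition \ref{prop:local}, with $(1-\kappa)/3$ in place of $\eps$ and $A=s$, to the remaining observations. Let $\hat\theta$ be the average of the $n$ outputs. For other values of $\xi'$, define $\hat\theta$ arbitrarily.

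Let $\|h\|\le c$. Given $\xi$ with $\|\xi'\|\le c'\sqrt n$, the law of $\hat\theta$ is within
\[
O\bigl(\sqrt n\|h\|^s+\|h\|^{s-1}\|\xi\|+n^{-s}\bigr)
\]
of $\cN(\theta+n^{-1/2}\sigma(h)\xi,\ \Sigma_0/n)$. The mixture of these Gaussian laws over $\xi$ is exactly $\cN(\theta,\Sigma(\theta)/n)$. So, given $\theta_0$, the error is
\[
\lesssim\sqrt n(\|h\|\wedge1)^s+\sqrt d\,(\|h\|\wedge1)^{s-1}+n^{-s}.
\]
This bound holds trivially for $\|h\|>c$. By Assumption \ref{as} and Jensen's inequality, its expectation is $O(\sqrt n(d/n)^{s/2})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mean}]
Let $\vartheta$ and $\Sigma$ be the mean and covariance of $P$. Fix $\gamma_0>0$ with $4\gamma_0<1-\alpha$, and a small $\eps'>0$. Let $\tilde\vartheta$ and $\tilde\Sigma$ be the sample mean and covariance of the first $\lceil\eps'n\rceil$ observations. Then $\tilde\Sigma-\Sigma=T-(\tilde\vartheta-\vartheta)^{\otimes2}$, where $T$ is the centered average of the matrices $(X_j-\vartheta)^{\otimes2}$.

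Up to bounded factors, $\|\tilde\vartheta-\vartheta\|^2$ is a diagram with two empirical vertices and one edge, and ${\rm tr}\,T^p$ is a cycle of $p$ empirical vertices. Lemma \ref{lem:mom} gives, for every even $p$,
\[
\E\|\tilde\vartheta-\vartheta\|^p\lesssim_p n^{-2\gamma_0p},\qquad\E\|T\|^p\le\E\,{\rm tr}\,T^p\lesssim_p d\,n^{-2\gamma_0p}.
\]
So, with probability $1-O(n^{-A})$, both $\|\tilde\vartheta-\vartheta\|$ and $\|\tilde\Sigma-\Sigma\|$ are at most $n^{-\gamma_0}$.

Condition on a first subsample for which this holds. For the other observations, put $\zeta_j:=X_j-\tilde\vartheta+\xi_j$ with independent $\xi_j\sim\cN(0,(I_d-\tilde\Sigma)_+)$. These vectors are tame and have mean $\vartheta-\tilde\vartheta$. Since $\Sigma\preceq I_d$, the negative part of $I_d-\tilde\Sigma$ has norm at most $n^{-\gamma_0}$. Hence $\|\E\zeta_j\otimes\zeta_j-I_d\|\lesssim n^{-\gamma_0}$.

Apply Proposition \ref{prop:B} with $\gamma=\gamma_0/3$, with $\eps'$ in place of $\eps$, and with $n':=\lfloor n/(1+3\eps')\rfloor$ in place of $n$. Adding $\tilde\vartheta$ to the output gives a vector whose law is within $O(n^{-A})$ of $\cN(\vartheta,(1+\eps')I_d/n')$. For small $\eps'$, we have $(1+\eps')/n'\le(1+\eps)/n$. Adding independent Gaussian noise completes the construction.
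\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
(i) Let $n':=\lceil Ln\rceil$ and $r^2:=d/(12Ln)$, so that $n'r^2\le d/6$. By a volume argument, the ball of radius $r$ around the origin contains points $\theta_1,\dots,\theta_J$, with $J\ge2^d$, at mutual distances at least $r/2$. Let $\varphi$ be a smooth function supported in $[-1/25,1/25]$ with $\varphi(0)=1$. For signs $\sigma_j=\pm1$, put
\[
f(\theta):=c_sr^s\sum_{j=1}^J\sigma_j\,\varphi\bigl(\|\theta-\theta_j\|^2/r^2\bigr).
\]
The summands have disjoint supports, so $\|f^{(k)}\|\lesssim_kc_sr^{s-k}$ for all $k$. Hence $\|f\|_{C^s}\le1$ if $c_s$ is small enough. In particular, $I_\cQ=f'\otimes f'\preceq I_d$, and $\cQ$ is $s$-regular by Section \ref{sec:ex}.

Let $\Lambda_j$ be the likelihood ratio of $\theta_j$ to $0$ in the model $\cG^{n'}$. Then $\E_0\Lambda_j^2=e^{n'\|\theta_j\|^2}\le e^{d/6}$. Averaging over random signs shows that, for some choice of the signs,
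\[
\E_0\Bigl|\frac1J\sum_j\sigma_j\Lambda_j\Bigr|\le\bigl(e^{d/6}/J\bigr)^{1/2}\le e^{-d/4}.
\]
Thus every randomized statistic $g$ in $\cG^{n'}$ with $|g|\le1$ satisfies $J^{-1}\sum_j\sigma_j\E_{\theta_j}g\le e^{-d/4}$. In $\cQ^n$, the sign of the sample mean gives this average the value $2\Phi(c_s\sqrt n\,r^s)-1$. Therefore
\[
2\delta(\cG^{n'},\cQ^n)\ge2\Phi(c_s\sqrt n\,r^s)-1-e^{-d/4},
\]
which proves the claim.

(ii) The derivatives of the log-density are $\xi U$ and $-U\otimes U$. They are tame, so the model is $s$-regular for every $s$, with $I_\cP=I_d$. For $n\ge d$, the least squares estimator satisfies
\[
\|\hat\theta-\theta\|^2\overset d=\chi^2_d/\chi^2_{n-d+1},
\]
with independent chi-square variables (Hotelling's distribution). This verifies Assumption \ref{as}.

Consider the loss $1\{n\|\hat\theta-\theta\|^2>t\}$. The least squares estimator is minimax for it. This follows from Anderson's lemma, applied given the design to the priors $\cN(0,\tau^2I_d)$ with $\tau\to\infty$. For $d\le n/2$,
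\[
n\|\hat\theta-\theta\|^2=\frac{nd}{n-d+1}+O_\Prob(\sqrt d),\qquad\frac{nd}{n-d+1}\ge d+\frac{d(d-1)}n .
\]
In $\cG^n$, the sample mean satisfies $n\|\bar X-\theta\|^2=d+O_\Prob(\sqrt d)$. Take $t:=d+d^2/(2n)$. If $d/n^{2/3}\to\infty$, then $\sqrt d=o(d^2/n)$. The minimax risk therefore tends to $1$ in $\cP^n$ and to $0$ in $\cG^n$. Hence $\delta(\cP^n,\cG^n)\to1$.
\end{proof}

\end{document}
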